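\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,enumerate}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\LL}{\mathcal L}
\newcommand{\E}{\mathsf E}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\mm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Weak type H\"ormander--Mikhlin theorems]
{Weak type $(1,1)$ H\"ormander--Mikhlin theorems: Schur multipliers and
Fourier multipliers on unimodular groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


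\begin{abstract}
We prove that H\"ormander--Mikhlin--Schur multipliers on $\R^n\times\R^n$ are
of weak type $(1,1)$ under Sobolev regularity of any order $\sigma>n/2$, which
solves a problem posed by Parcet. We also obtain the weak type $(1,1)$ estimate
for Mikhlin multipliers associated with an $n$-dimensional cocycle of a
unimodular group, without assuming that the group is amenable or that the
symbol is radial. This answers a question of Junge. If the Mikhlin condition is
imposed on both $m(g)$ and $m(g^{-1})$, every order $\sigma>n/2$ suffices. If it
is imposed on $m(g)$ alone, the critical order is $\max\{n/2,\,n-3/2\}$. The
proofs combine a Calder\'on--Zygmund decomposition along block diagonal
matrices, an estimate for its off-diagonal terms that needs no kernel
regularity, and a transference principle through the Euclidean motion group.
\end{abstract}

\maketitle

\section{Introduction}

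The multiplier theorem of Mikhlin \cite{Mik} and H\"ormander \cite{Hor} says
that a symbol $m$ on $\R^n$ with
\begin{equation}\label{mikhlin}
|\partial^\gamma m(\xi)|\le C|\xi|^{-|\gamma|},\qquad |\gamma|\le [n/2]+1,
\end{equation}
defines a bounded Fourier multiplier on $L_p(\R^n)$ for $1<p<\infty$. There are
two endpoint estimates behind it: the multiplier maps $L_\infty$ into
$\mathrm{BMO}$, and $L_1$ into $L_{1,\infty}$.

This theorem has two main noncommutative extensions. Junge, Mei and Parcet
\cite{JMP14,JMP18} considered Fourier multipliers on group von Neumann algebras
whose symbols are lifted to $\R^n$ by a cocycle. Later, Conde-Alonso,
Gonz\'alez-P\'erez, Parcet and Tablate \cite{CGPT} proved that the Schur
multiplier $S_M:(f(x,y))\mapsto(M(x,y)f(x,y))$ is completely bounded on the
Schatten class $S_p$, $1<p<\infty$, whenever
\begin{equation}\label{hms}
|\partial_x^\gamma M(x,y)|+|\partial_y^\gamma M(x,y)|\le C|x-y|^{-|\gamma|},
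\qquad |\gamma|\le [n/2]+1 .
\end{equation}
The endpoint estimates of \cite{JMP14} and \cite{CGPT} are of
$\mathrm{BMO}$ type.

The weak type theory has developed separately. After the work of
Randrianantoanina \cite{Ran} on martingale transforms, Parcet \cite{Par09}
proved the weak type $(1,1)$ inequality for Calder\'on--Zygmund operators acting
on operator-valued functions, and this led to the solution of the
Nazarov--Peller conjecture \cite{CPSZ}. Cadilhac, Conde-Alonso and Parcet
\cite{CCP} then found a simpler Calder\'on--Zygmund decomposition, which Hong,
Liu and Xu \cite{HLX} applied to the non-smooth kernels arising from ergodic
averages. Very recently, convolution kernels under H\"ormander's condition
\cite{HWWX1} and rough kernels \cite{CLW,HWWX2,Lai} have been treated as well.
The kernels in these results on singular integrals are scalar. The kernels
attached to the multipliers of \cite{JMP14,CGPT} are operator-valued, and they
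do not commute with the projections of the decomposition.

For this reason the $L_1$ endpoint of both multiplier theorems has, as far as we
know, remained open. According to the introduction of \cite{CCP}, the problem
for group von Neumann algebras was raised by Junge in 2010. The problem for
\eqref{hms} is stated in Parcet's survey \cite[Remark 1.3]{Par25}. The closest
earlier result that we know is \cite[Theorem C]{CCP}. It concerns \emph{radial}
symbols, and gives the weak type $(1,1)$ of the associated Herz--Schur
multiplier, and that of the Fourier multiplier when the group is \emph{discrete
and amenable}. Amenability cannot be removed by a general comparison of Fourier
and Schur multipliers, since this comparison fails on $L_p$ for free groups
\cite{GPPW}.

In this paper we solve both problems. We first fix some notation. Let $\M$ be a
von Neumann algebra with a normal semifinite faithful trace. It serves as an
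algebra of coefficients, and no constant will depend on it. Fix a smooth radial
function $0\le\varphi\le1$ supported in $\{2/3\le|\xi|\le3/2\}$ with
$\sum_{j\in\Z}\varphi(2^{-j}\xi)=1$ for $\xi\ne0$. For $m:\R^n\to\C$ continuous
outside the origin, put
\begin{align*}
\|m\|_{\HH^\sigma}&=|m(0)|+\sup_{j\in\Z}\|\varphi\, m(2^j\cdot)\|_{H^\sigma},\\
\|m\|_{\CC^\sigma}&=|m(0)|+\sup_{j\in\Z}\|\varphi\, m(2^j\cdot)\|_{C^\sigma}.
\end{align*}
Here $\|F\|_{H^\sigma}^2=\int|\widehat F(z)|^2(1+|z|^2)^\sigma dz$, and
$C^\sigma$ is the H\"older space, or the space of functions with $\sigma$
bounded continuous derivatives if $\sigma$ is an integer. Condition
\eqref{mikhlin} makes both norms finite for $\sigma=[n/2]+1$.

\begin{thm}\label{schur}
Let $\sigma>n/2$, let $\mu$ be a $\sigma$-finite Borel measure on $\R^n$, and
let $\N=\mathcal B(L_2(\mu))\overline\otimes\M$. Suppose that
$M:\R^n\times\R^n\to\C$ is a Borel function with
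$$
[M]_\sigma:=\sup_x\|M(x,x+\cdot)\|_{\HH^\sigma}
+\sup_y\|M(y+\cdot,y)\|_{\HH^\sigma}<\infty .
$$
Then
$$
\|S_Mf\|_{L_{1,\infty}(\N)}\le C_{n,\sigma}[M]_\sigma\|f\|_{L_1(\N)},
\qquad f\in L_1(\N).
$$
\end{thm}

\begin{remark}
For Lebesgue measure the diagonal is negligible, so every symbol satisfying
\eqref{hms} defines a map from $S_1$ to $S_{1,\infty}$. By interpolation and
duality one recovers the $S_p$ theorem of \cite{CGPT}. For $n=\sigma=1$ the
theorem applies to divided differences of Lipschitz functions, the case treated
in \cite{CPSZ}. Neither result is used in our proof.
\end{remark}

We turn to groups. Let $G$ be a second countable locally compact unimodular
group with left regular representation $\lambda$. Equip its von Neumann algebra
$\LL G$ with the Plancherel trace, and put $\LL=\LL G\overline\otimes\M$. A
bounded measurable function $m$ on $G$ defines an operator on $L_2(\LL)$ by
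$$
T_m:\int_G\lambda_g\otimes\widehat f(g)\,dg\longmapsto
\int_Gm(g)\,\lambda_g\otimes\widehat f(g)\,dg .
$$
An \emph{$n$-dimensional cocycle} is a continuous map $\beta:G\to\R^n$, together
with a continuous homomorphism $\alpha:G\to O(n)$, such that
$\beta(gg')=\beta(g)+\alpha_g\beta(g')$.

\begin{thm}\label{two}
Let $\sigma>n/2$ and let $\beta$ be an $n$-dimensional cocycle of $G$. If
$m(g)=m_1(\beta(g))=m_2(\beta(g^{-1}))$ for all $g\in G$, then
$$
\|T_mf\|_{L_{1,\infty}(\LL)}\le
C_{n,\sigma}\big(\|m_1\|_{\HH^\sigma}+\|m_2\|_{\HH^\sigma}\big)\|f\|_{L_1(\LL)},
\qquad f\in L_1(\LL).
$$
\end{thm}

A pair of liftings is also what is used in \cite{JMP14} for the $\mathrm{BMO}$
estimate. Since $|\beta(g^{-1})|=|\beta(g)|$, one can take $m_2=m_1$ when $m_1$
is radial. Thus Theorem \ref{two} extends \cite[Theorem C(ii)]{CCP} from
discrete amenable groups to all the groups considered here.

A general symbol $m_1\circ\beta$ has no second lifting. Our third result
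determines how much smoothness is needed in that case. Put
$$
\sigma_n=\max\Big\{\frac n2,\ n-\frac32\Big\}.
$$

\begin{thm}\label{one}
Let $n\ge1$.
\begin{enumerate}[\rm(i)]
\item Let $\sigma>\sigma_n$. For every $G$, every $n$-dimensional cocycle
$\beta$ and every symbol $m=m_1\circ\beta$,
$$
\|T_mf\|_{L_{1,\infty}(\LL)}\le
C_{n,\sigma}\|m_1\|_{\CC^\sigma}\|f\|_{L_1(\LL)},\qquad f\in L_1(\LL).
$$
\item Let $0<\sigma<\sigma_n$, and let $1<p<2$ satisfy
$2\sigma_n(\frac1p-\frac12)>\sigma$. There are a countable discrete group $G$,
an $n$-dimensional cocycle $\beta$ and a function $m_1$ with
$\|m_1\|_{\CC^\sigma}<\infty$ such that $T_{m_1\circ\beta}$ is unbounded on
$L_p(\LL G)$. In particular it is not of weak type $(1,1)$.
\end{enumerate}
\end{thm}

\begin{remark}
(i) The Riesz transforms of a finite-dimensional cocycle, with symbols
$\langle\beta(g),\eta\rangle/|\beta(g)|$, are therefore of weak type $(1,1)$.
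Condition \eqref{mikhlin} on a single lifting is sufficient for all groups if
and only if $n\le4$. For $n\ge3$, $n-1$ derivatives suffice and $n-2$ do not. We
do not decide the borderline case $\sigma=\sigma_n$.

(ii) By Theorem \ref{one}(ii), the Sobolev criterion of \cite{JMP18}, if it is
read with one lifting only and with no restriction on $\alpha$, cannot hold for
all $p$ when $n\ge4$. There is no conflict with \cite[Theorem A]{JMP14}, where a
single lifting is required to have additional decay at $0$ and $\infty$.
\end{remark}

Our starting point is the treatment of non-smooth kernels in
\cite[Section 4]{HLX}, which builds on \cite{CCP}. There, averages of the
off-diagonal terms $p_kfq_k$ of the bad function are bounded in $L_2$ by the
positivity of $f$ alone, and the resulting estimates are summed according to the
gap between two scales. We run this argument in a different filtration, namely
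the matrices that are block diagonal with respect to the dyadic cubes of $\R^n$.
The decomposition then takes place in the matrix algebra itself, so that we may
use the regularity of $M$ in $x$ on some terms and its regularity in $y$ on the
others. The main estimate is Lemma \ref{key}: a gap of $s$ scales costs only a
factor $\sqrt s$. It yields the following criterion, which is related to the
results of \cite{Ran,PR} on martingale transforms.

\begin{thm}\label{crit}
Let $\N$ be a semifinite von Neumann algebra and let
$\N_0\subset\dots\subset\N_N$ be von Neumann subalgebras with trace preserving
conditional expectations $\E_k$. Assume that $\E_kf\le\kappa\,\E_{k-1}f$ for
some $\kappa\ge1$, all $f\ge0$ and $1\le k\le N$. Let $T_1,\dots,T_N$ be bounded
operators on $L_2(\N)$ and $T=\sum_jT_j$. Suppose that $w_1,\dots,w_D\in\N$
$(D\ge1)$, $A>0$ and $\omega_s\ge0$ have the following properties.
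\begin{enumerate}[\rm(i)]
\item $T_j=T_j\E_j$ for each $j$, and $\|T:L_2(\N)\to L_2(\N)\|\le A$.
\item Let $0\le k<j\le N$, and let $p\in\N_k$ and $e\in\N$ be projections with
$ew_ip=0$ for all $i$. Then, for $h\in L_1(\N)\cap L_2(\N)$,
$$
\|e\,T_j(ph)\|_1\le\omega_{j-k}\|ph\|_1,\qquad
\|T_j(hp)\,p^\perp\|_1\le\omega_{j-k}\|hp\|_1 .
$$
\end{enumerate}
Then, with an absolute constant $C$,
$$
\|Tf\|_{1,\infty}\le
C\Big(A\sqrt{\kappa D}+\sum_{s\ge1}\sqrt s\,\omega_s\Big)\|f\|_1 .
$$
\end{thm}

For Theorems \ref{schur} and \ref{two} we take $D=1$ and $w_1=1$. For Theorem
\ref{one}, the $w_i$ are matrix coefficients of $O(n)$, and the factor $\sqrt D$
produces the exponent $n-3/2$.

The second ingredient is a transference principle. The group $G$ acts on the
right on $\Omega=\R^n\times O(n)$ by
\begin{equation}\label{action}
(x,U)g=(x+U\beta(g),\,U\alpha_g),
\end{equation}
preserving the product of Lebesgue and Haar measure. Let $\widetilde T_m$ be the
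operator that multiplies the $g$-th Fourier coefficient by $m(g)$ in
$\N=(L_\infty(\Omega)\rtimes G)\overline\otimes\M$.

\begin{prop}\label{trans}
If $\|\widetilde T_mf\|_{L_{1,\infty}(\N)}\le C_0\|f\|_{L_1(\N)}$ for all $f$,
then $\|T_mf\|_{L_{1,\infty}(\LL)}\le4C_0\|f\|_{L_1(\LL)}$ for all $f$.
\end{prop}

The proof uses compression by F\o lner sets, as in \cite{NR,CS}. Here the
F\o lner sets lie in the motion group $\Omega$, so nothing is required of $G$.

Section \ref{prel} contains the preliminaries, and Theorem \ref{crit} is proved
in Section \ref{weak}. In Section \ref{redu} we reduce multipliers to block
diagonal martingales and prove Theorem \ref{schur}. Proposition \ref{trans} and
Theorem \ref{two} are proved in Section \ref{group}, and Theorem \ref{one} in
Section \ref{single}.

\smallskip
\textbf{Notation.} We write $X\lesssim Y$ if $X\le CY$ with $C$ depending only
on $n$ and on fixed exponents, and $p^\perp=1-p$ for a projection $p$. Weak type
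inequalities are proved for $f\in L_1\cap L_2$, where the operators are
initially defined. They extend to $L_1$ by density.

\section{Preliminaries}\label{prel}

\subsection{Noncommutative $L_p$ spaces}

We refer to \cite{FK,PX} for noncommutative integration, and denote the trace of
the algebra under consideration by $\tau$. For a measurable operator $x$ put
$d_x(t)=\tau(\chi_{(t,\infty)}(|x|))$, so that
$\|x\|_{1,\infty}=\sup_{t>0}t\,d_x(t)$. The number $d_x(0)$ is the trace of the
left support of $x$, and also of its right support. We have
\begin{equation}\label{dist}
d_{x+y}(s+t)\le d_x(s)+d_y(t),\qquad s,t\ge0 .
\end{equation}

\begin{lem}\label{limit}
{\rm(i)} If $x_k\to x$ in $L_2$, then
$\|x\|_{1,\infty}\le\liminf\|x_k\|_{1,\infty}$ and
$\|x\|_1\le\liminf\|x_k\|_1$.

{\rm(ii)} If $x=\sum_{s\ge0}x_s$ in $L_2$ and
$\|x_s\|_{1,\infty}\le c\,2^{-\eta s}$ with $\eta>0$, then
$\|x\|_{1,\infty}\le C_\eta c$.
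\end{lem}

\begin{proof}
For $0<\delta<1$ we have
$d_x(t)\le d_{x_k}((1-\delta)t)+(\delta t)^{-2}\|x-x_k\|_2^2$, which gives the
first assertion. The second follows by pairing with contractions that belong to
$L_2$. For (ii), apply \eqref{dist} to the partial sums with the levels
$t_s=t(1-2^{-\eta/2})2^{-\eta s/2}$, and use (i).
\end{proof}

\subsection{Two kernel models}

We work with an algebra $\N$, a Borel space $\Omega$ and a map
$\pi:\Omega\to\R^n$ of one of the following two kinds. A \emph{symbol} is a
bounded Borel function $K$ on $\Omega\times\Omega$, whose variables are always
called $(u,v)$.

\begin{enumerate}
\item[(S)] $\Omega=\R^n$, $\pi$ is the identity and
$\N=\mathcal B(L_2(\mu))\overline\otimes\M$. Then
$L_2(\N)=L_2(\Omega\times\Omega;L_2(\M))$, and
$(S_Kf)(u,v)=K(u,v)f(u,v)$.

\item[(G)] $\Omega=\R^n\times O(n)$, $\pi(x,U)=x$ and
$\N=(L_\infty(\Omega)\rtimes G)\overline\otimes\M$, where
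$(\lambda_ga\lambda_g^*)(u)=a(ug)$ for the action \eqref{action}. Since $G$ is
unimodular and preserves the measure, the dual weight is a trace
\cite[Chapter X]{Tak}. The expansion $f=\int f(\cdot,g)\lambda_g\,dg$ identifies
$L_2(\N)$ with $L_2(\Omega\times G;L_2(\M))$, and we put
$(S_Kf)(u,g)=K(u,ug)f(u,g)$.
\end{enumerate}

In both models bounded Borel functions on $\Omega$ are elements of $\N$, and
$S_Kf=afb$ if $K(u,v)=a(u)b(v)$. The map $K\mapsto S_K$ is an algebra
homomorphism into $\mathcal B(L_2(\N))$ with $\|S_K\|\le\sup|K|$. It turns
bounded pointwise convergence into strong convergence. We put
$$
\|K\|_\mm=\sup\big\{\|S_Kf\|_1:\ f\in L_1(\N)\cap L_2(\N),\ \|f\|_1\le1\big\}.
$$
This quantity depends only on the operator $S_K$.

\begin{lem}\label{sob}
Let $\sigma>n/2$ and $0<\eps<\min\{1,\sigma-n/2\}$. Let
$F:\Omega\times\R^n\to\C$ be a Borel function such that each $F(u,\cdot)$ is
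continuous with $\|F(u,\cdot)\|_{H^\sigma}\le1$. If
$\rho,\rho':\Omega\to\R^n$ are Borel maps with $|\rho-\rho'|\le\delta$, then
$$
\|F(u,\rho v)\|_\mm\lesssim1,\qquad
\|F(u,\rho v)-F(u,\rho'v)\|_\mm\lesssim\delta^\eps .
$$
The same holds with $u$ and $v$ interchanged.
\end{lem}

\begin{proof}
We begin with a classical observation. Suppose that
$K(u,v)=\sum_ia_i(u)b_i(v)$ with Borel functions satisfying
$\sum_i|a_i|^2\le A^2$ and $\sum_i|b_i|^2\le B^2$. Write $f=f_1f_2$ with
$\|f_1\|_2\|f_2\|_2=\|f\|_1$. Then
$$
\sum_i\|a_ifb_i\|_1\le\Big(\sum_i\|a_if_1\|_2^2\Big)^{1/2}
\Big(\sum_i\|f_2b_i\|_2^2\Big)^{1/2}\le AB\|f\|_1 .
$$
The series for $K$ converges boundedly and pointwise, so $\|K\|_\mm\le AB$.

Let $k_\xi\in H^\sigma$ represent evaluation at $\xi$. By Fourier inversion,
$\|k_\xi\|_{H^\sigma}\lesssim1$ and
$$
\|k_\xi-k_{\xi'}\|_{H^\sigma}^2\lesssim
\int_{\R^n}\frac{|e^{iz\cdot\xi}-e^{iz\cdot\xi'}|^2}{(1+|z|^2)^\sigma}\,dz
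\lesssim|\xi-\xi'|^{2\eps}.
$$
The two symbols in the statement are $\langle F(u,\cdot),k_{\rho v}\rangle$ and
$\langle F(u,\cdot),k_{\rho v}-k_{\rho'v}\rangle$. Expand these inner products
in an orthonormal basis of $H^\sigma$ and apply the observation. The
coefficients of $F(u,\cdot)$ are Borel in $u$, because the $k_\xi$ span a dense
subspace. The argument is symmetric in $u$ and $v$.
\end{proof}

Let $\mathcal Q$ be a countable Borel partition of $\R^n$, and put
$e_Q=\chi_Q\circ\pi$. Then
\begin{equation}\label{pinch}
\E_{\mathcal Q}f=\sum_{Q\in\mathcal Q}e_Qfe_Q
\end{equation}
is the trace preserving conditional expectation onto the block diagonal algebra
$\bigoplus_Qe_Q\N e_Q$. On $L_2(\N)$ it is the multiplier with symbol
$\sum_Qe_Q(u)e_Q(v)$. Letting $\mathcal Q$ run through finer and finer dyadic
partitions, we get from Lemma \ref{limit}(i) that
\begin{equation}\label{diag}
\|\chi_{\{\pi u=\pi v\}}\|_\mm\le1 .
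\end{equation}

\subsection{Noncommutative Calder\'on--Zygmund decomposition}\label{czd}

Let $(\N_k)_{0\le k\le N}$ be as in Theorem \ref{crit}. Fix a height $\ell>0$
and a positive $f\in L_1(\N_N)\cap L_2(\N_N)$, and put $f_k=\E_kf$. Cuculescu's
projections \cite{Cuc} are defined by $q_{-1}=1$ and
$$
p_k=\chi_{(\ell,\infty)}(q_{k-1}f_kq_{k-1}),\qquad q_k=q_{k-1}-p_k,
\qquad 0\le k\le N.
$$
They belong to $\N_k$, and the functional calculus gives
\begin{equation}\label{cuc}
q_kf_kq_k\le\ell q_k,\qquad p_kf_kp_k\ge\ell p_k,\qquad p_kf_kq_k=0 .
\end{equation}
Put $q=q_N$ and $a_k=\tau(p_kf)$. Then $\tau(p_kf_j)=a_k$ for $j\ge k$. Since
$\sum_kp_k=q^\perp$, we have
\begin{equation}\label{mass}
\ell\,\tau(p_k)\le a_k,\qquad \sum_ka_k\le\|f\|_1,\qquad
\ell\,\tau(q^\perp)\le\|f\|_1 .
\end{equation}

The next proposition is the decomposition of \cite{CCP}. We modify its first
term because $f_0$ need not be bounded by $\ell$.

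\begin{prop}\label{dec}
Put $g_0=0$, $g_k=p_kf_kp_k$ for $1\le k\le N$, and
$$
g=qfq+\sum_{k=1}^Ng_k,\qquad b_k=p_kfq_k+q_kfp_k+p_kfp_k-g_k,\qquad
b=\sum_{k=0}^Nb_k .
$$
Then $f=g+b$, $\|g\|_2^2\le\kappa\ell\|f\|_1$, and $\E_kb_k=0$ for $k\ge1$.
\end{prop}

\begin{proof}
We have $b_k+g_k=q_{k-1}fq_{k-1}-q_kfq_k$, so $f=g+b$. The identity $\E_kb_k=0$
follows from the last relation in \eqref{cuc}. For $k\ge1$ we have
$p_k\le q_{k-1}$, hence $g_k\le\kappa\,p_kf_{k-1}p_k\le\kappa\ell p_k$. Also
$qfq=q_Nf_Nq_N\le\ell q$. Thus $0\le g\le\kappa\ell$. Finally,
$\tau(g)=\tau(qf)+\sum_{k\ge1}a_k\le\|f\|_1$.
\end{proof}

\section{Proof of Theorem \ref{crit}: weak type $(1,1)$ estimate}\label{weak}

By \eqref{dist} it is enough to consider $f\ge0$. Since $T=T\E_N$, we may also
assume that $f=f_N$. We use the notation of Subsection \ref{czd}, with a height
$\ell$ to be chosen at the end.

\subsection{A lemma on the off-diagonal terms}

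\begin{lem}\label{key}
For $1\le s\le N$,
$$
\sum_{k=0}^{N-s}\|p_kf_{k+s}q_k\|_1\le(1+\sqrt s)\,\|f\|_1 .
$$
\end{lem}

\begin{proof}
Put $j=k+s$ and split
$$
p_kf_jq_k=p_kf_jq_j+p_kf_j(q_k-q_j).
$$
The first term is estimated in $L_2$, as in \cite[Section 4]{HLX}. By
\eqref{cuc},
$$
\|p_kf_jq_j\|_2^2\le\|p_kf_j^{1/2}\|_2^2\,\|f_j^{1/2}q_j\|_\infty^2\le\ell a_k .
$$
Hence, by H\"older's inequality and \eqref{mass},
$$
\|p_kf_jq_j\|_1\le\tau(p_k)^{1/2}(\ell a_k)^{1/2}\le a_k .
$$
For the second term, $q_k-q_j=p_{k+1}+\dots+p_j$, so
$$
\|p_kf_j(q_k-q_j)\|_1\le\|p_kf_j^{1/2}\|_2\,\|f_j^{1/2}(q_k-q_j)\|_2
=a_k^{1/2}(a_{k+1}+\dots+a_{k+s})^{1/2}.
$$
Sum over $k$ and apply the Cauchy--Schwarz inequality. Each $a_i$ occurs in at
most $s$ of the brackets, so the second terms contribute at most
$\sqrt s\sum_ka_k$. The lemma follows from \eqref{mass}.
\end{proof}

\subsection{Estimate for the bad function}

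Let $\zeta^\perp$ be the supremum of the left supports of
$w_1q^\perp,\dots,w_Dq^\perp$. Then
\begin{equation}\label{zeta}
\tau(\zeta^\perp)\le D\,\tau(q^\perp),\qquad
\zeta w_ip_k=0\quad\text{for all }i,k.
\end{equation}
If $1\le j\le k$, then $T_jb_k=T_j\E_j\E_kb_k=0$. If $j>k$, then
$T_jb_k=T_j\E_jb_k=T_jx_{k,j}+T_jy_{k,j}$, where
$$
x_{k,j}=p_kf_jq_k+p_kf_jp_k-g_k,\qquad y_{k,j}=q_kf_jp_k .
$$
Note that $x_{k,j}=p_kx_{k,j}$, $y_{k,j}=y_{k,j}p_k$ and $q\le p_k^\perp$.
Assumption (ii), with $p=p_k$ and $e=\zeta$, gives
$$
\|\zeta(T_jb_k)q\|_1\le\omega_{j-k}\big(\|x_{k,j}\|_1+\|y_{k,j}\|_1\big)
\le2\omega_{j-k}\big(a_k+\|p_kf_jq_k\|_1\big).
$$
Put $W=\sum_{s\ge1}\sqrt s\,\omega_s$. Summing first over the pairs with $j-k=s$
and using Lemma \ref{key}, we obtain
$$
\|\zeta(Tb)q\|_1\le\sum_{s\ge1}2\omega_s(2+\sqrt s)\|f\|_1\le6W\|f\|_1 .
$$
Now $Tb=\zeta(Tb)q+\zeta^\perp Tb+\zeta(Tb)q^\perp$. Therefore \eqref{dist},
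\eqref{mass} and \eqref{zeta} yield
\begin{equation}\label{bad}
d_{Tb}(t/2)\le d_{\zeta(Tb)q}(t/2)+\tau(\zeta^\perp)+\tau(q^\perp)
\le\Big(\frac{12W}t+\frac{2D}\ell\Big)\|f\|_1 .
\end{equation}

\subsection{Estimate for the good function}

By Chebyshev's inequality, assumption (i) and Proposition \ref{dec},
\begin{equation}\label{good}
d_{Tg}(t/2)\le\frac{4A^2\kappa\ell}{t^2}\|f\|_1 .
\end{equation}
Given $t>0$, choose $\ell=tA^{-1}\sqrt{D/\kappa}$. Adding \eqref{bad} and
\eqref{good}, we get
$t\,d_{Tf}(t)\le(6A\sqrt{\kappa D}+12W)\|f\|_1$. This proves Theorem
\ref{crit}. \qed

\section{Proof of Theorem \ref{schur}: reduction to block diagonal
martingales}\label{redu}

The two propositions of this section hold in both models (S) and (G).

\begin{prop}\label{euclid}
Let $(M_j)_{j\in\Z}$ be symbols, only finitely many of them nonzero. Let
$w_1,\dots,w_D$ be bounded Borel functions on $\Omega$, and let $A,B>0$ and
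$0<\eps\le1$. Assume the following.
\begin{enumerate}[\rm(a)]
\item $M_j(u,v)=0$ when $|\pi u-\pi v|>2^{j+1}$. Moreover $\sum_j|M_j|\le A$
and $\|M_j\|_\mm\le B$.
\item For every $j$, every $\delta>0$ and every Borel map $\rho:\Omega\to\R^n$
with $|\rho-\pi|\le\delta2^j$, there are bounded Borel functions
$F_0,\dots,F_D$ on $\Omega\times\R^n$ such that
\begin{align*}
\|M_j(u,v)-F_0(u,\rho v)\|_\mm&\le B\delta^\eps,\\
\Big\|M_j(u,v)-\sum_{i=1}^Dw_i(u)F_i(v,\rho u)\Big\|_\mm&\le B\delta^\eps .
\end{align*}
\end{enumerate}
Then $\|\sum_jS_{M_j}f\|_{1,\infty}\le C_{n,\eps}(A\sqrt D+B)\|f\|_1$.
\end{prop}

\begin{proof}
We use the familiar shifted dyadic systems (see for example \cite{Mei}). For
$\nu\in\{0,\frac13\}^n$ and $j\in\Z$, let
$$
\mathcal Q_j^\nu=\big\{2^{j+4}\big([0,1)^n+l+(-1)^j\nu\big):\ l\in\Z^n\big\}.
$$
Each cube of $\mathcal Q_j^\nu$ is the union of $2^n$ cubes of
$\mathcal Q_{j-1}^\nu$. Choose $1$-periodic Lipschitz functions
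$\eta_0,\eta_{1/3}:\R\to[0,1]$ with sum $1$, such that $\eta_c$ vanishes at all
points within distance $1/8$ of $c+\Z$. Put
$$
\psi_j^\nu(x)=\prod_{i=1}^n\eta_{\nu_i}\big((-1)^j2^{-j-4}x_i\big).
$$
Then $\sum_\nu\psi_j^\nu=1$, and the Lipschitz constant of $\psi_j^\nu$ is
$O(2^{-j})$. If $\psi_j^\nu(x)\ne0$ and $|x-y|\le2^{j+1}$, then $x$ and $y$ lie
in the same cube of $\mathcal Q_j^\nu$.

By \eqref{dist} it suffices to fix $\nu$ and estimate $T=\sum_jT_j$, where $T_j$
has symbol $\psi_j^\nu(\pi u)M_j(u,v)$. Let $\E_j$ be the expectation
\eqref{pinch} for $\mathcal Q_j^\nu$, and let $\N_j$ be its range. These
algebras increase with $j$. If $Q$ has children $Q_1,\dots,Q_{2^n}$ and $f\ge0$,
the Cauchy--Schwarz inequality gives $e_Qfe_Q\le2^n\sum_ie_{Q_i}fe_{Q_i}$. Hence
$\E_jf\le2^n\E_{j-1}f$.

Choose $J_0<J_1$ such that $M_j=0$ unless $J_0<j\le J_1$. We apply Theorem
\ref{crit} to $(\N_j)_{J_0\le j\le J_1}$, with $\kappa=2^n$. The symbol of $T_j$
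vanishes unless $\pi u$ and $\pi v$ lie in the same cube of $\mathcal Q_j^\nu$,
so $T_j=T_j\E_j$. The symbol of $T$ is bounded by $A$. This verifies assumption
(i).

To verify (ii), let $k<j$, and let $\rho u$ be the center $c_Q$ of the cube
$Q\in\mathcal Q_k^\nu$ that contains $\pi u$. Then $|\rho-\pi|\le\delta2^j$ with
$\delta=8\sqrt n\,2^{k-j}$. Symbols of the form $F(v,\rho u)$ and $F(u,\rho v)$
act respectively by
$$
h\mapsto\sum_{Q\in\mathcal Q_k^\nu}e_Q\,h\,F(\cdot,c_Q)
\qquad\text{and}\qquad
h\mapsto\sum_{Q\in\mathcal Q_k^\nu}F(\cdot,c_Q)\,h\,e_Q .
$$
Elements of $\N_k$ commute with the $e_Q$. So the first map commutes with left
multiplication by $\N_k$, and the second with right multiplication by $\N_k$.

Take $F_0,\dots,F_D$ from (b), and let $T'$ and $T''$ have the symbols
$$
\sum_{i=1}^Dw_i(u)\psi_j^\nu(\rho u)F_i(v,\rho u)
\qquad\text{and}\qquad \psi_j^\nu(\pi u)F_0(u,\rho v).
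$$
For $p$ and $e$ as in (ii), $T'(ph)$ has the form $\sum_iw_iph_i$, and
$T''(hp)=T''(h)p$. Thus
$$
e\,T'(ph)=0,\qquad T''(hp)\,p^\perp=0 .
$$
On the other hand, (a) and (b) give
$$
\|T_j-T'\|_{L_1\to L_1}\le
B\,\|\psi_j^\nu\circ\pi-\psi_j^\nu\circ\rho\|_\infty+B\delta^\eps
\lesssim B\,2^{-\eps(j-k)}
$$
and $\|T_j-T''\|_{L_1\to L_1}\le B\delta^\eps$. Therefore (ii) holds with
$\omega_s\lesssim B2^{-\eps s}$, and Theorem \ref{crit} applies.
\end{proof}

\begin{prop}\label{general}
Let $\sigma>n/2$. Let $\Phi,\Psi:\Omega\times\R^n\to\C$ be Borel functions with
$\|\Phi(u,\cdot)\|_{\HH^\sigma}\le1$ and $\|\Psi(u,\cdot)\|_{\HH^\sigma}\le1$
for all $u$. Suppose that the symbols $\Phi(u,\pi v-\pi u)$ and
$\Psi(v,\pi u-\pi v)$ define the same operator $S$. Then
$\|Sf\|_{1,\infty}\le C_{n,\sigma}\|f\|_1$.
\end{prop}

\begin{proof}
Put $\Phi_j(u,\xi)=\varphi(\xi)\Phi(u,2^j\xi)$, and define $\Psi_j$ in the same
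way. Multiplying the two given symbols by $\varphi(2^{-j}(\pi v-\pi u))$, we see
that
$$
M_j(u,v)=\Phi_j\big(u,2^{-j}(\pi v-\pi u)\big)\qquad\text{and}\qquad
\Psi_j\big(v,2^{-j}(\pi u-\pi v)\big)
$$
define the same operator. At each point at most two of the $M_j$ are nonzero,
and they are uniformly bounded by the Sobolev embedding.

The $H^\sigma$ norm is translation invariant. So Lemma \ref{sob} applies to the
functions $\Phi_j(u,\xi-2^{-j}\pi u)$ and $\Psi_j(v,\xi-2^{-j}\pi v)$, and to
the maps $2^{-j}\pi$ and $2^{-j}\rho$. It shows that conditions (a) and (b) of
Proposition \ref{euclid} hold with $A,B\lesssim1$, $D=1$, $w_1=1$ and
$$
F_0(u,y)=\Phi_j\big(u,2^{-j}(y-\pi u)\big),\qquad
F_1(v,x)=\Psi_j\big(v,2^{-j}(x-\pi v)\big).
$$
Hence the operators $\sum_{|j|\le J}S_{M_j}$ are of weak type $(1,1)$ uniformly
in $J$. They converge strongly on $L_2(\N)$ to $S-S_0$, where $S_0$ has symbol
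$\Phi(u,0)\chi_{\{\pi u=\pi v\}}$. By \eqref{diag}, $S_0$ is a contraction on
$L_1(\N)$. Lemma \ref{limit}(i) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{schur}]
Normalize $[M]_\sigma=1$, and apply Proposition \ref{general} in model (S) with
$\Phi(x,\xi)=M(x,x+\xi)$ and $\Psi(y,\xi)=M(y+\xi,y)$.
\end{proof}

\section{Proof of Theorem \ref{two}}\label{group}

From now on we work in model (G), where
$(\widetilde T_mf)(u,g)=m(g)f(u,g)$. The algebra $\LL$ is a von Neumann
subalgebra of $\N$, but the two traces are different.

\begin{proof}[Proof of Proposition \ref{trans}]
Let $\Omega_r=\{u\in\Omega:|\pi u|\le r\}$, let $v_r$ be its measure, and put
$e_r=\chi_{\Omega_r}\in\N$. For $h\in L_2(\LL)\cap\LL$, the operators $e_rh$ and
$he_r$ have the kernels $\chi_{\Omega_r}(u)\widehat h(g)$ and
$\chi_{\Omega_r}(ug)\widehat h(g)$. Hence
\begin{equation}\label{iso}
\|e_rh\|_{L_2(\N)}^2=\|he_r\|_{L_2(\N)}^2=v_r\|h\|_{L_2(\LL)}^2 .
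\end{equation}
Thus $h\mapsto he_r$ extends to all of $L_2(\LL)$. The extension is given by the
same kernel, and $a(he_r)=(ah)e_r$ for $a\in\LL$. The set
$\{u\notin\Omega_r:ug\in\Omega_r\}$ has measure at most
$\min\{v_r,\,v_{r+|\beta(g)|}-v_r\}$. By dominated convergence,
\begin{equation}\label{folner}
\lim_{r\to\infty}v_r^{-1}\|e_r^\perp(he_r)\|_{L_2(\N)}^2=0,\qquad
h\in L_2(\LL).
\end{equation}

By truncation and Lemma \ref{limit}(i) we may assume that
$f\in L_1(\LL)\cap\LL$. Write $f=f_1f_2$ with $f_i\in L_2(\LL)\cap\LL$ and
$\|f_i\|_2^2=\|f\|_1$. Then \eqref{iso} gives
$\|e_rfe_r\|_{L_1(\N)}\le v_r\|f\|_1$. Put $h=T_mf$. Comparing kernels, we find
$\widetilde T_m(e_rfe_r)=e_r(he_r)$, so that
\begin{equation}\label{compressed}
\|e_r(he_r)\|_{L_{1,\infty}(\N)}\le C_0v_r\|f\|_1 .
\end{equation}

Fix $t>0$ and put $P=\chi_{(t,\infty)}(|h|)\in L_2(\LL)\cap\LL$. The polar
decomposition of $h$ provides $a\in\LL$ with $\|a\|\le1/t$ and $ah=P$. Then
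$$
Pe_r=y+y',\qquad y=a\,e_r(he_r),\quad y'=a\,e_r^\perp(he_r).
$$
Since $Pe_r$ is a contraction, \eqref{iso}, \eqref{dist} and \eqref{compressed}
imply
\begin{align*}
v_r\,d_h(t)=\|Pe_r\|_{L_2(\N)}^2
&\le\int_0^12s\,\big(d_y(s/2)+d_{y'}(s/2)\big)\,ds\\
&\le\frac{4C_0v_r\|f\|_1}t+4\|y'\|_{L_2(\N)}^2 .
\end{align*}
Here $d_h$ is computed in $\LL$, while $d_y$ and $d_{y'}$ are computed in $\N$.
Divide by $v_r$ and let $r\to\infty$. By \eqref{folner} we obtain
$t\,d_h(t)\le4C_0\|f\|_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
For $u=(x,U)$ put $\Phi(u,\xi)=m_1(U^{-1}\xi)$ and
$\Psi(u,\xi)=m_2(U^{-1}\xi)$. Since $\varphi$ is radial, rotations preserve the
$\HH^\sigma$ norm. Let $v=ug=(x+U\beta(g),U\alpha_g)$. Using
$\beta(g^{-1})=-\alpha_g^{-1}\beta(g)$, we get
$$
\Phi(u,\pi v-\pi u)=m_1(\beta(g)),\qquad
\Psi(v,\pi u-\pi v)=m_2(\beta(g^{-1})).
$$
So both symbols define the operator $\widetilde T_m$. It remains to apply
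Propositions \ref{general} and \ref{trans}.
\end{proof}

\section{Proof of Theorem \ref{one}}\label{single}

Fix a smooth radial function $\widetilde\varphi$ that is supported in
$\{1/2\le|\xi|\le2\}$ and equals $1$ on $\{2/3\le|\xi|\le3/2\}$.

\subsection{Sufficiency of $\sigma>\sigma_n$}

\begin{lem}\label{dim}
For each integer $L\ge1$, there is a space $V_L$ of continuous functions on
$O(n)$, with $\dim V_L\lesssim L^{2\sigma_n}$, that contains the function
$U\mapsto P(U^{-1}\xi)$ for every $\xi\in\R^n$ and every polynomial $P$ of
degree at most $L$.
\end{lem}

\begin{proof}
For $n=1$ the group has two elements, and there is nothing to prove. Let
$n\ge2$, and let $\mathcal Y_l$ be the space of spherical harmonics of degree
$l$. Then $\dim\mathcal Y_l\lesssim(1+l)^{n-2}$, and the function
$\theta\mapsto P(|\xi|\theta)$ on the unit sphere belongs to
$\bigoplus_{l\le L}\mathcal Y_l$ \cite[Chapter IV]{SW}. For $Y\in\mathcal Y_l$,
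the function $U\mapsto Y(U^{-1}\theta)$ is a matrix coefficient of the
representation of $O(n)$ on $\mathcal Y_l$. Let $V_L$ be the span of the matrix
coefficients of these representations for $l\le L$. Its dimension is at most
$\sum_{l\le L}(\dim\mathcal Y_l)^2\lesssim L^{2n-3}\le L^{2\sigma_n}$.
\end{proof}

\begin{lem}\label{approx}
Let $\sigma>0$ not be an integer, and let $F$ be supported in
$\{2/3\le|\xi|\le3/2\}$ with $\|F\|_{C^\sigma}\le1$. Then
$F=\sum_{s\ge0}F^{(s)}$, where $F^{(s)}$ is the product of $\widetilde\varphi$
and a polynomial of degree at most $2^s$, and for each $a\ge0$,
$$
\|F^{(s)}\|_\infty\lesssim2^{-s\sigma},\qquad
\|F^{(s)}\|_{H^a}\lesssim2^{s(a-\sigma)} .
$$
\end{lem}

\begin{proof}
We use two classical facts from approximation theory \cite{Tim}. By Jackson's
theorem there are polynomials $P_s$ of degree at most $2^s$ with
$|F-P_s|\lesssim2^{-s\sigma}$ on $[-4,4]^n$. By Bernstein's inequality, a
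polynomial $P$ of degree at most $L$ satisfies
$$
\sup_{[-2,2]^n}|\partial^\gamma P|\le C_\gamma L^{|\gamma|}\sup_{[-4,4]^n}|P| .
$$
Put $P_{-1}=0$ and $F^{(s)}=\widetilde\varphi\,(P_s-P_{s-1})$. The series
converges uniformly to $\widetilde\varphi F=F$, and
$\|\partial^\gamma F^{(s)}\|_\infty\le C_\gamma2^{s(|\gamma|-\sigma)}$. This
gives the Sobolev estimate when $a$ is an integer. The general case follows by
H\"older's inequality on the Fourier side.
\end{proof}

\begin{proof}[Proof of Theorem \ref{one}{\rm(i)}]
After decreasing $\sigma$ slightly, we may assume that it is not an integer. Let
$\|m_1\|_{\CC^\sigma}\le1$. Choose $a>n/2$ and $0<\eps<\min\{1,a-n/2\}$ with
$a+\eps<\sigma$. By Lemma \ref{approx}, write
$\varphi\,m_1(2^j\cdot)=\sum_{s\ge0}m_{j,s}$. For $u=(x,U)$ put
$$
M_{j,s}(u,v)=m_{j,s}\big(2^{-j}U^{-1}(\pi v-\pi u)\big).
$$
Fix $s$, and let $w_1,\dots,w_D$ be a basis of $V_{2^s}$ that is orthonormal in
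$L_2(O(n))$. We regard the $w_i$ as functions on $\Omega$. We claim that the
symbols $(M_{j,s})_{|j|\le J}$ satisfy the assumptions of Proposition
\ref{euclid} with
$$
A\lesssim2^{-s\sigma},\qquad B\lesssim2^{-s(\sigma-a-\eps)},\qquad
D\lesssim2^{2s\sigma_n}.
$$

Condition (a) and the first inequality in (b) follow from Lemmas \ref{sob} and
\ref{approx}, exactly as in the proof of Proposition \ref{general}, with $a$ in
place of $\sigma$. For the second inequality in (b), consider
$$
M'(u,v)=m_{j,s}\big(2^{-j}U^{-1}(\pi v-\rho u)\big).
$$
Since $\widetilde\varphi$ is radial, Lemma \ref{dim} gives
$m_{j,s}(U^{-1}\xi)=\sum_iw_i(U)c_i(\xi)$, where the functions
$c_i(\xi)=\int m_{j,s}(U^{-1}\xi)\overline{w_i(U)}\,dU$ are bounded and
continuous. Thus $M'$ has the required form, with
$F_i(v,x)=c_i(2^{-j}(\pi v-x))$.

Moreover $(M_{j,s}-M')(u,v)=F(u,2^{-j}\pi v)$, where $F(u,\cdot)$ is the
difference of the translates of $m_{j,s}\circ U^{-1}$ by $2^{-j}\pi u$ and by
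$2^{-j}\rho u$. These two vectors are at distance at most $\delta$. Since
$|e^{iz\cdot\xi}-1|\le2|z|^\eps|\xi|^\eps$, we get
$$
\|F(u,\cdot)\|_{H^a}\lesssim\delta^\eps\|m_{j,s}\|_{H^{a+\eps}}
\lesssim\delta^\eps2^{-s(\sigma-a-\eps)} .
$$
The first estimate of Lemma \ref{sob} now proves the claim.

By Proposition \ref{euclid} and Lemma \ref{limit}(i), the operator $S^{(s)}$
with symbol $\sum_{j\in\Z}M_{j,s}$ satisfies
$$
\|S^{(s)}f\|_{1,\infty}\lesssim
\big(2^{-s(\sigma-\sigma_n)}+2^{-s(\sigma-a-\eps)}\big)\|f\|_1 .
$$
The series $\sum_sS^{(s)}$ converges in norm on $L_2(\N)$. Its sum differs from
$\widetilde T_m$ by the operator with symbol $m_1(0)\chi_{\{\pi u=\pi v\}}$. By
Lemma \ref{limit}(ii) and \eqref{diag}, $\widetilde T_m$ is of weak type
$(1,1)$. Proposition \ref{trans} completes the proof.
\end{proof}

\subsection{Failure for $\sigma<\sigma_n$}

Fix a smooth function $0\le\psi\le1$ that is supported in the open unit ball of
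$\R^n$ and equals $1$ for $|\xi|\le1/2$. A Mikhlin symbol may have unrelated
angular profiles on different dyadic annuli. The next lemma uses this freedom.

\begin{lem}\label{matrix}
Let $n\ge3$ and $1<p<2$. Let $L\ge2$ be an integer and $r=L^{2n-3}$. There are
$U_1,\dots,U_r\in O(n)$, unit vectors $\theta_1,\dots,\theta_r$, and smooth
functions $F_1,\dots,F_r$ on $\R^n$ with
$\|\partial^\gamma F_b\|_\infty\le C_\gamma L^{|\gamma|}$, such that
$$
K=\frac1r\big(F_b(U_a^{-1}\theta_b)\big)_{1\le a,b\le r}
\qquad\text{satisfies}\qquad \|K\|_{S_p}\gtrsim r^{\frac1p-\frac12}.
$$
\end{lem}

\begin{proof}
Let $(z_i)$ be a maximal $2/L$-separated subset of the unit sphere, and put
$\psi_i(\xi)=\psi(L(\xi-z_i))$. These functions have disjoint supports, and the
mean of $\sum_i\psi_i^2$ over the sphere is bounded below independently of $L$.
Choose the $U_a$, the $\theta_b$ and signs $\epsilon_{b,i}$ independently and
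uniformly at random. Put $F_b=\sum_i\epsilon_{b,i}\psi_i$ and
$k_{ab}=F_b(U_a^{-1}\theta_b)$. Then $|k_{ab}|\le1$, the bounds on the
derivatives hold, and
\begin{equation}\label{m2}
\mathbb E\|K\|_{S_2}^2=\mathbb E\,k_{11}^2\gtrsim1 .
\end{equation}

Next,
$$
\mathbb E\|K\|_{S_4}^4=r^{-4}\sum_{a,a',b,b'}
\mathbb E\,[k_{ab}k_{a'b}k_{ab'}k_{a'b'}] .
$$
The terms with $a=a'$ or $b=b'$ contribute at most $2/r$. Consider one of the
other terms, and put $W=U_{a'}U_a^{-1}$, which is Haar distributed. The average
of $k_{ab}k_{a'b}$ over the signs is
$\sum_i\psi_i(U_a^{-1}\theta_b)\psi_i(U_{a'}^{-1}\theta_b)$. This number lies in
$[0,1]$, and it vanishes unless $|W\theta_b-\theta_b|\le2/L$. The signs for $b$
and $b'$ are independent, so the term is at most
\begin{equation}\label{prob}
\mathbb P\big(|W\theta_b-\theta_b|\le2/L,\ |W\theta_{b'}-\theta_{b'}|\le2/L\big).
\end{equation}

Condition on $\theta_b$ and $\theta_{b'}$, and let $\phi\in(0,\pi)$ be the angle
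between them. The first event has probability $O(L^{-(n-1)})$. Given
$W\theta_b$, the point $W\theta_{b'}$ is uniformly distributed on an
$(n-2)$-dimensional sphere of radius $\sin\phi$. So the second event has
conditional probability $O((L\sin\phi)^{-(n-2)})$. The density of $\phi$ is a
constant multiple of $(\sin\phi)^{n-2}$. Hence \eqref{prob} is
$O(L^{-(2n-3)})$, and
\begin{equation}\label{m4}
\mathbb E\|K\|_{S_4}^4\lesssim1/r .
\end{equation}

Define $\vartheta\in(0,1)$ by $\frac12=\frac{1-\vartheta}p+\frac\vartheta4$, so
that $\frac{\vartheta}{4(1-\vartheta)}=\frac1p-\frac12$. By H\"older's
inequality,
$$
\big(\mathbb E\|K\|_{S_2}^2\big)^{1/2}\le
\big(\mathbb E\|K\|_{S_p}^p\big)^{(1-\vartheta)/p}
\big(\mathbb E\|K\|_{S_4}^4\big)^{\vartheta/4}.
$$
With \eqref{m2} and \eqref{m4} this gives
$(\mathbb E\|K\|_{S_p}^p)^{1/p}\gtrsim r^{1/p-1/2}$, so some outcome has the
required property.
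\end{proof}

\begin{proof}[Proof of Theorem \ref{one}{\rm(ii)}]
We shall use the following consequence of the interpolation inequality for
H\"older norms: if $\|\partial^\gamma F\|_\infty\le C_\gamma L^{|\gamma|}$ for
all $\gamma$, then $\|F\|_{C^\sigma}\lesssim L^\sigma$.

Suppose first that $n\ge3$, so that $2\sigma_n=2n-3$. For each $L\ge2$, take
$r$, $K^L$, $U_a^L$, $\theta_b^L$ and $F_b^L$ from Lemma \ref{matrix}. Assign to
the pairs $(L,b)$ distinct positive multiples $j(L,b)$ of $3$, and put
$$
m_1(\xi)=\sum_{L,b}L^{-\sigma}\,\widetilde\varphi\big(2^{-j(L,b)}\xi\big)\,
F_b^L\big(\xi/|\xi|\big),\qquad m_1(0)=0 .
$$
The terms are supported in disjoint dyadic annuli, so
$\|m_1\|_{\CC^\sigma}<\infty$.

Let $G_0$ be the countable subgroup of $\R^n\rtimes O(n)$ generated by the
elements $g_a^L=(0,U_a^L)$ and $h_b^L=(2^{j(L,b)}\theta_b^L,I)$, with the
discrete topology. It carries the cocycle $\beta(x,U)=x$, $\alpha_{(x,U)}=U$.
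Let $m=m_1\circ\beta$. Fix $L$ and drop it from the notation. Then
$$
m(g_a^{-1}h_b)=m_1\big(2^{j(L,b)}U_a^{-1}\theta_b\big)
=L^{-\sigma}F_b(U_a^{-1}\theta_b).
$$
In $\LL G_0\otimes M_r$ consider the unitaries
$V=\sum_a\lambda_{g_a}\otimes e_{aa}$ and
$V'=\sum_b\lambda_{h_b}\otimes e_{bb}$. Let $P=r^{-1}\sum_{a,b}e_{ab}$, a
projection of rank one, and put $f=V^*(1\otimes P)V'$. Then
$$
(T_m\otimes\mathrm{id})f=L^{-\sigma}\,V^*(1\otimes K)V' .
$$
Consequently
$$
\frac{\|(T_m\otimes\mathrm{id})f\|_p}{\|f\|_p}=L^{-\sigma}\|K\|_{S_p}
\gtrsim L^{(2n-3)(\frac1p-\frac12)-\sigma},
$$
which tends to infinity with $L$.

To remove the matrix coefficients, let $\Gamma$ be the group of finitely
supported permutations of $\mathbb N$. Its von Neumann algebra is a
$\mathrm{II}_1$ factor, so it contains every $M_r$ with its normalized trace.
Put $G=G_0\times\Gamma$, and compose the cocycle with the projection onto $G_0$.
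The resulting multiplier is $T_m\otimes\mathrm{id}_{\LL\Gamma}$, which is
unbounded on $L_p(\LL G)$.

For $n\le2$ we have $2\sigma_n=n$, and the classical example with random signs
applies. Take $G=\Z^n$, with $\beta$ the inclusion and $\alpha$ trivial. For
$L=4,4^2,\dots$ let $\Lambda_L=(L,2L]^n\cap\Z^n$. By Khintchine's inequality
there are signs $\epsilon_k$ with
$\|\sum_{k\in\Lambda_L}\epsilon_kz^k\|_{L_p(\mathbb T^n)}\gtrsim L^{n/2}$,
whereas
$\|\sum_{k\in\Lambda_L}z^k\|_{L_p(\mathbb T^n)}\lesssim L^{n(1-1/p)}$. The
function
$$
m_1(\xi)=\sum_LL^{-\sigma}\sum_{k\in\Lambda_L}\epsilon_k\psi(2(\xi-k))
$$
has finite $\CC^\sigma$ norm. The norm of its multiplier on $L_p(\mathbb T^n)$
is at least a constant times $L^{n(1/p-1/2)-\sigma}$ for every such $L$, and is
therefore infinite.

In both cases the multiplier is bounded on $L_2$. By real interpolation it
cannot be of weak type $(1,1)$.
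\end{proof}

\begin{thebibliography}{99}

\bibitem{CCP} L. Cadilhac, J. M. Conde-Alonso, J. Parcet, Spectral multipliers
in group algebras and noncommutative Calder\'on--Zygmund theory, J. Math. Pures
Appl. \textbf{163} (2022), 450--472.

\bibitem{CLW} J. Cao, W. Li, L. Wu, Weak type $(1,1)$ estimates for
noncommutative rough singular integrals, arXiv:2610.15633.

\bibitem{CPSZ} M. Caspers, D. Potapov, F. Sukochev, D. Zanin, Weak type
commutator and Lipschitz estimates: resolution of the Nazarov--Peller
conjecture, Amer. J. Math. \textbf{141} (2019), 593--610.

\bibitem{CS} M. Caspers, M. de la Salle, Schur and Fourier multipliers of an
amenable group acting on non-commutative $L^p$-spaces, Trans. Amer. Math. Soc.
\textbf{367} (2015), 6997--7013.

\bibitem{CGPT} J. M. Conde-Alonso, A. M. Gonz\'alez-P\'erez, J. Parcet,
E. Tablate, Schur multipliers in Schatten--von Neumann classes, Ann. of Math.
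\textbf{198} (2023), 1229--1260.

\bibitem{Cuc} I. Cuculescu, Martingales on von Neumann algebras, J. Multivariate
Anal. \textbf{1} (1971), 17--27.

\bibitem{FK} T. Fack, H. Kosaki, Generalized $s$-numbers of $\tau$-measurable
operators, Pacific J. Math. \textbf{123} (1986), 269--300.

\bibitem{GPPW} A. Gonz\'alez-P\'erez, J. Parcet, J. P\'erez Garc\'ia, S. Wang,
Radial Schur multipliers on trees and the failure of Fourier--Schur
transference, arXiv:2610.15881.

\bibitem{HLX} G. Hong, W. Liu, B. Xu, Quantitative mean ergodic inequalities:
power bounded operators acting on one single noncommutative $L_p$ space, arXiv
preprint, January 2023.

\bibitem{HWWX1} G. Hong, L. Wang, X. Wang, B. Xu, Noncommutative maximal weak
type $(1,1)$ estimates for convolution operators under $L_1$-H\"ormander
conditions, arXiv:2610.25761.

\bibitem{HWWX2} G. Hong, L. Wang, X. Wang, B. Xu, A noncommutative weak
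$L_1$-estimate for rough singular integrals, arXiv:2610.25339.

\bibitem{Hor} L. H\"ormander, Estimates for translation invariant operators in
$L^p$ spaces, Acta Math. \textbf{104} (1960), 93--140.

\bibitem{JMP14} M. Junge, T. Mei, J. Parcet, Smooth Fourier multipliers on group
von Neumann algebras, Geom. Funct. Anal. \textbf{24} (2014), 1913--1980.

\bibitem{JMP18} M. Junge, T. Mei, J. Parcet, Noncommutative Riesz transforms --
dimension free bounds and Fourier multipliers, J. Eur. Math. Soc. \textbf{20}
(2018), 529--595.

\bibitem{Lai} X. Lai, Weak type $(1,1)$ boundedness of noncommutative singular
integral operators with rough kernels, arXiv:2609.38671.

\bibitem{Mei} T. Mei, BMO is the intersection of two translates of dyadic BMO,
C. R. Math. Acad. Sci. Paris \textbf{336} (2003), 1003--1006.

\bibitem{Mik} S. G. Mikhlin, On the multipliers of Fourier integrals, Dokl.
Akad. Nauk SSSR \textbf{109} (1956), 701--703.

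\bibitem{NR} S. Neuwirth, \'E. Ricard, Transfer of Fourier multipliers into
Schur multipliers and sumsets in a discrete group, Canad. J. Math. \textbf{63}
(2011), 1161--1187.

\bibitem{Par09} J. Parcet, Pseudo-localization of singular integrals and
noncommutative Calder\'on--Zygmund theory, J. Funct. Anal. \textbf{256} (2009),
509--593.

\bibitem{Par25} J. Parcet, The impact of Schur multipliers in harmonic analysis
and operator algebras, arXiv:2510.17732.

\bibitem{PR} J. Parcet, N. Randrianantoanina, Gundy's decomposition for
non-commutative martingales and applications, Proc. London Math. Soc.
\textbf{93} (2006), 227--252.

\bibitem{PX} G. Pisier, Q. Xu, Non-commutative $L^p$-spaces, Handbook of the
Geometry of Banach Spaces, Vol. 2, North-Holland, 2003, 1459--1517.

\bibitem{Ran} N. Randrianantoanina, Non-commutative martingale transforms,
J. Funct. Anal. \textbf{194} (2002), 181--212.

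\bibitem{SW} E. M. Stein, G. Weiss, Introduction to Fourier Analysis on
Euclidean Spaces, Princeton University Press, 1971.

\bibitem{Tak} M. Takesaki, Theory of Operator Algebras II, Springer, 2003.

\bibitem{Tim} A. F. Timan, Theory of Approximation of Functions of a Real
Variable, Pergamon Press, 1963.

\end{thebibliography}

\end{document}
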